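\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Map}{Map}

\title[Amenable groupoids without comparison]{Minimal amenable \'etale groupoids need not have dynamical comparison}
\author{Claude}
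\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a minimal, effective, amenable Hausdorff \'etale groupoid with compact unit space can fail dynamical comparison. Every unital stably finite classifiable $C^*$-algebra is the $C^*$-algebra of a principal groupoid of this kind. In a second example the $C^*$-algebra is a Kirchberg algebra. In a third it is finite but not stably finite, so the dichotomy between stable finiteness and pure infiniteness fails for simple nuclear $C^*$-algebras of untwisted groupoids.
\end{abstract}

\maketitle
\tableofcontents

%======================================================================
\section{Introduction}

\subsection{Context and motivation}
When can one open set in the unit space of an \'etale groupoid be cut into pieces and moved disjointly into another? Invariant measures give a necessary condition. The groupoid has \emph{dynamical comparison} if a strict inequality for every invariant probability measure is sufficient. Kerr \cite{Ke} developed this property for group actions as a counterpart of strict comparison in $C^*$-algebras. For minimal groupoids it is one of the two constituents of Ma and Wu's almost elementariness, which in the amenable case makes the $C^*$-algebra classifiable \cite{MW}.

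The basic question is whether minimality and amenability already imply comparison. For free actions of countable groups on compact metrizable spaces this is \cite[Problem~XXXIII]{STW}. The zero-dimensional case has recently been settled. Glasner and Liu proved comparison for all actions of countably infinite amenable groups on compact zero-dimensional spaces \cite{GL}. Elek and Tim\'ar proved that minimal amenable principal groupoids on the Cantor set are almost finite or purely infinite \cite{ET}. Liu, Ma and Wu proved comparison for minimal amenable ample groupoids with compact unit space \cite{LMW}. In the other direction, Boldrini and Prasad constructed minimal Cantor actions without comparison, including some whose crossed products have strict comparison \cite{BP}. By the results just quoted, those actions are not amenable.

Ample groupoids do not suffice to model classifiable $C^*$-algebras; the Jiang--Su algebra $\JS$, for instance, has too few projections. General \'etale groupoids do suffice. Li found twisted models \cite{Li}, and untwisted principal models are now available by work of Ivanov and Raad \cite{IR} and of Evington and Sibbel \cite{ES}. In this paper we answer the comparison question for general \'etale groupoids, both with and without invariant measures.

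The case without invariant measures is tied to a second question: is a simple groupoid $C^*$-algebra always stably finite or purely infinite? This is known under additional hypotheses on a type semigroup \cite{BL,RS,ACHMT}. R{\o}rdam constructed a simple nuclear $C^*$-algebra which is neither \cite{Ro}, and Keuppens and Mart\'inez described it by a twisted groupoid \cite{KM}. R{\o}rdam's obstruction lives in nontrivial line bundles, and to our knowledge no nuclear example without a twist was known.

\begin{theorem}[Main theorem]\label{thm:main}
There are second countable, locally compact Hausdorff, minimal, effective, amenable \'etale groupoids $G$ with compact unit space which do not have dynamical comparison. Each of the following can be arranged.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ is principal, and $C^*(G)$ is any prescribed unital stably finite classifiable $C^*$-algebra.
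\item $G$ has no invariant probability measure, and $C^*(G)$ is a UCT Kirchberg algebra.
\item $G$ has no invariant probability measure, and $C^*(G)$ is finite but not stably finite.
\end{enumerate}
\end{theorem}

Part (a) is Theorem~\ref{thm:finite}, which also rules out $m$-comparison for every $m$. Parts (b) and (c) are Theorem~\ref{thm:traceless}. By (a) and (b), classifiability of $C^*(G)$ does not imply comparison for $G$, even when $C^*(G)$ is the CAR algebra or $\JS$. Part (c) answers the second question.

\begin{corollary}[Failure of the dichotomy]\label{cor:dichotomy}
There is a unital, simple, separable, nuclear $C^*$-algebra which is neither stably finite nor purely infinite and has a Cartan subalgebra with trivial Weyl twist.
\end{corollary}

Our groupoids are not constructed as transformation groupoids, and we make no claim about \cite[Problem~XXXIII]{STW} itself.

\subsection{The method of proof}
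We start from the idea of Ivanov and Raad \cite{IR} that finite coverings can do the work of line bundles without creating a twist. They use coverings to carry torsion in $K_0$. We use them to carry Euler classes modulo $2$, which then obstruct comparison as in the constructions of Villadsen \cite{Vi} and R{\o}rdam \cite{Ro}. There are two difficulties. The permutation bundle of a covering has a nowhere vanishing section, so its own Euler class is zero. Moreover, in (a) and (b) the obstruction must be invisible to the $C^*$-algebra. Three ingredients deal with this.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Coverings with divisible permutation bundles} (Section~\ref{ss:brauer}). The classical Brauer relation for the Klein four-group gives sets with exactly one free orbit whose permutation representations are highly divisible. We use them as multiplicities of connecting maps. Bisections detect the single free orbit, while the $C^*$-algebra only detects the representation.
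\item \emph{Grafting} (Section~\ref{ss:graft}). We attach such coverings to the building blocks of \cite{IR} without changing the invariant of the limit, and so that the limit is $\JS$-stable.
\item \emph{Isotropy which selects a summand} (Section~\ref{sec:groupoid}). In (b) and (c) the arrows between two families of units form a covering, whose deck group is an isotropy group. A character of this group singles out a nontrivial line bundle in the permutation bundle. The isotropy is confined to a meagre set, so the groupoid is effective.
\end{enumerate}
The path space in (3) is modelled on R{\o}rdam's construction, on Kumjian's Pimsner algebras of infinite multiplicity \cite{Ku}, and on groupoids of self-similar actions \cite{Ne}. Products of spheres of rapidly growing dimension were used to obstruct equivariant maps by Dranishnikov and West \cite{DW}.

\subsection{Organization}
\emph{Part~I} (Section~\ref{sec:common}) contains the definitions and the topological lemma used in all cases. \emph{Part~II} (Sections~\ref{sec:blocks}--\ref{sec:finiteproof}) proves (a): it constructs an inductive system, identifies its limit, and establishes the obstruction. \emph{Part~III} (Sections~\ref{sec:groupoid}--\ref{sec:tracelessproof}) proves (b) and (c), and is independent of Part~II.

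\subsection{Conventions}\label{ss:conv}
Groupoids are second countable, locally compact, Hausdorff and \'etale. A $C^*$-algebra is \emph{classifiable} if it is separable, simple, nuclear and $\JS$-stable and satisfies the UCT. Unital classifiable $C^*$-algebras are determined by their \emph{invariant}, which consists of $K_0$, the class of the unit, $K_1$, the tracial state space $T(\cdot)$ and the pairing \cite[Theorem~A]{CGSTW}. For a finite set $\Omega$ we write $M_\Omega$ for the matrices indexed by $\Omega$, and $\tr$ for the normalized trace.

A groupoid $G$ is amenable if and only if $C^*_r(G)$ is nuclear \cite{ADR}. In that case $C^*(G)=C^*_r(G)$, and this algebra satisfies the UCT \cite{Tu}. If $G$ is minimal and effective, then $C^*_r(G)$ is simple, and simplicity implies minimality \cite{Re}. When the unit space is compact, the invariant probability measures are exactly the restrictions of tracial states.

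\subsection{Statement on the use of Artificial Intelligence}
This paper was written by an AI system and has not been refereed.

%======================================================================
\part*{Part I: Common foundations}

\section{Comparison, coverings and a Borsuk--Ulam lemma}\label{sec:common}

\subsection{Dynamical comparison}

\begin{definition}[{\cite{Ke,MW}}]
Let $G$ be a groupoid with compact unit space $X$, and let $m\ge0$. For $K\subset X$ compact and $U\subset X$ open, write $K\prec_mU$ if there are open bisections $W_1,\dots,W_k$ and \emph{colours} $c(1),\dots,c(k)\in\{0,\dots,m\}$ such that the sources $s(W_i)$ cover $K$, the ranges $r(W_i)$ lie in $U$, and ranges of the same colour are pairwise disjoint.

The groupoid has \emph{$m$-comparison} if $K\prec_mU$ whenever $K\subset V$ and $U,V$ are nonempty open sets with $\mu(V)<\mu(U)$ for every invariant probability measure $\mu$. \emph{Dynamical comparison} is $0$-comparison.
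\end{definition}

If there is no invariant probability measure, dynamical comparison says that $X\prec_0U$ for every nonempty open set $U$.

\subsection{Coverings of products of projective spaces}
Let a finite group $\Gamma$ act freely on a compact metrizable space $P$, and let $\Omega$ be a finite $\Gamma$-set. Then $P\times_\Gamma\Omega\to P/\Gamma$ is a finite covering. Its \emph{covering algebra} $C(P,M_\Omega)^\Gamma$ is the untwisted $C^*$-algebra of the equivalence relation whose classes are the fibres \cite[Proposition~2.10]{IR}.

For us $\Gamma=(\Z/2)^r$ acts on $S^{d_1}\times\dots\times S^{d_r}$ by antipodal maps. The quotient $M=\prod_i\R P^{d_i}$ has
\[
H^*(M;\Z/2)=(\Z/2)[t_1,\dots,t_r]/(t_1^{d_1+1},\dots,t_r^{d_r+1}).
\]
Every real representation of $\Gamma$ is a sum of characters. The line bundle of a character has first Stiefel--Whitney class $\sum t_i$, summed over the generators on which the character is nontrivial. The next lemma is a standard form of the Borsuk--Ulam theorem; compare \cite{FH}.

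\begin{lemma}\label{lem:BU}
Let $\ell_1,\dots,\ell_N$ be real line bundles over $M$ such that $w_1(\ell_\nu)$ is the sum of $t_{i(\nu)}$ and some variables of smaller index. Suppose that each $i$ occurs at most $d_i$ times as $i(\nu)$. Then $w_N(\bigoplus_\nu\ell_\nu)\ne0$. In particular every section of $\bigoplus_\nu\ell_\nu$ has a zero.
\end{lemma}

\begin{proof}
The class is $\prod_\nu w_1(\ell_\nu)$. In the lexicographic order with $t_r>\dots>t_1$ its leading monomial is $\prod_\nu t_{i(\nu)}$. By hypothesis this belongs to the monomial basis of $H^*(M;\Z/2)$.
\end{proof}

%======================================================================
\part*{Part II: The stably finite case}

Throughout this part, $A$ is a unital stably finite classifiable $C^*$-algebra.

\section{The stably finite case: building blocks and connecting maps}\label{sec:blocks}

We first state what we need from \cite{IR} and prepare an inductive system with the invariant of $A$. We then attach a covering to each of its blocks.

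\subsection{Blocks and monomial maps}

\begin{definition}
A \emph{block} is an algebra $B=C^*(R)$, where $R$ is a given principal groupoid with compact unit space and orbits of bounded size. Restriction to an orbit $O$ gives a matrix $b_O\in M_O$, and the maps $b\mapsto b_O$ are the irreducible representations of $B$.

A \emph{cell} is an open invariant set $\R^e\times\Omega$ of units, $e\ge1$, over which $R$ is $\R^e\times\Omega\times\Omega$. We write $b(x)\in M_\Omega$ for the matrix of $b$ at $x\in\R^e$.

A unital homomorphism $\varphi\colon B\to B'$ of blocks is \emph{monomial} if every orbit $O'$ of $B'$ can be identified with a disjoint union of orbits $O_1,\dots,O_k$ of $B$, repetitions allowed, so that $\varphi(b)_{O'}=\bigoplus_ib_{O_i}$ for all $b$. We call the $O_i$ the \emph{constituents} of $O'$.
\end{definition}

\begin{proposition}[{\cite[Proposition~2.34]{IR}}]\label{prop:limit}
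An inductive limit of blocks along injective monomial maps is $C^*_r(G)$ for a principal groupoid $G$. The unit space of $G$ is the inverse limit of the unit spaces, and the canonical expectation $\EE$ restricts to diagonal compression on each block.
\end{proposition}

The hypotheses of the cited criterion hold because monomial maps commute with diagonal compression and preserve the elements whose matrices are all diagonal, all monomial, or all nonnegative monomial. The last of these classes has dense span by \cite[Remark~2.35]{IR}.

\begin{theorem}[{\cite[Lemmas~5.14 and~7.1, Proposition~9.3]{IR}}]\label{thm:IR}
There is a sequence of blocks, each having a cell, with injective monomial connecting maps, whose limit is simple and has the invariant of $A$.
\end{theorem}

The cells are the interval summands of \cite{IR}, which are present from some stage on. That the maps are monomial is the last step of the proof of \cite[Lemma~7.1]{IR}.

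\subsection{The initial system}
Let $Z_{2,3}$ be the prime dimension drop algebra. We use four facts.
\begin{enumerate}[label=(Z\arabic*)]
\item If a unital separable $C^*$-algebra $C$ unitally contains a subhomogeneous algebra without characters, then $C^{\otimes\infty}$ is $\JS$-stable \cite{DT}.
\item A unital separable $C^*$-algebra is $\JS$-stable if it admits an approximately central sequence of unital embeddings of $\JS$ \cite[Theorem~2.2]{TW}.
\item $Z_{2,3}$ is semiprojective \cite{ELP} and embeds unitally into $\JS$.
\item For $N\ge2$ the space of unital homomorphisms $Z_{2,3}\to M_N$ is nonempty and path-connected.
\end{enumerate}
To see (Z4), let $\pi_2,\pi_3$ be the irreducible endpoint representations. An interior evaluation is homotopic both to $3\pi_2$ and to $2\pi_3$. Since $U(N)$ is connected, every unital representation is homotopic to the unique sum $i\pi_2\oplus j\pi_3$ with $j\in\{0,1\}$ and $2i+3j=N$.

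\begin{lemma}\label{lem:initial}
There is a sequence of blocks $B_k$ with injective monomial connecting maps, whose limit $B$ is simple and has the invariant of $A$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item for all $k$ and $\varepsilon>0$, $B_k$ has an \emph{$\varepsilon$-small} cell, meaning that $\tau(h)<\varepsilon$ for all $\tau\in T(B)$ and all positive contractions $h$ supported in the cell;
\item for every $k$ and all large $l$ there is a unital homomorphism $Z_{2,3}\to B_l$ whose image commutes with the image of $B_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:IR} to $A$ and to $\JS$, obtaining limits $A'=\varinjlim A'_k$ and $C=\varinjlim C_k$. Put $B_k=A'_k\otimes C_k^{\otimes k}$, with the tensor product connecting maps and the unit in each new factor. These are blocks and injective monomial maps. The limit $B=A'\otimes C^{\otimes\infty}$ is simple. It has the invariant of $A$, by the K\"unneth theorem and because $C$ has a unique trace.

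For (a), the trace of $C$ induces a finite measure on a cell of $C_k$, so some subcell has measure less than $\varepsilon$. Take its product with cells of the other factors.

For (b), note that $C_l$ has no characters for large $l$, since $C$ has none. By (Z1), $C^{\otimes\infty}$ contains $Z_{2,3}$ unitally. The factor $C_l^{\otimes(l-k)}$ of $B_l$ commutes with the image of $B_k$, and these factors have limit $C^{\otimes\infty}$. Now apply (Z3).
\end{proof}

\subsection{A relation between permutation representations}\label{ss:brauer}
In the rest of Part~II, $H=(\Z/2)^2$.

\begin{lemma}\label{lem:brauer}
For every $m\ge1$ there is a finite $H$-set $S$ with exactly one free orbit such that the commutant of $H$ in $M_S$ contains $M_m$ unitally.
\end{lemma}

\begin{proof}
Let $\chi_1,\chi_2,\chi_3$ be the nontrivial characters of $H$. Let $S$ consist of one copy of $H$, of $m-1$ copies of each $H/\ker\chi_i$, and of two fixed points. We have $\C[H]=1+\chi_1+\chi_2+\chi_3$ and $\C[H/\ker\chi_i]=1+\chi_i$. Hence $\C[S]=m(3+\chi_1+\chi_2+\chi_3)$.
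\end{proof}

\subsection{The enlarged blocks}\label{ss:graft}
We pass to a subsequence of the system of Lemma~\ref{lem:initial}, chosen inductively, and denote it by $(B_n,\xi_n)_{n\ge0}$. \emph{Stage $n$} consists of the block $B_n$, a $2^{-n}$-small cell $\R^e\times\Omega_n$ of $B_n$, an action of $\Gamma_n=H^n$ on $\Omega_n$, and positive even integers $d_1,\dots,d_n$. At stage $0$ the block and the small cell are arbitrary.

The group $\Gamma_n$ acts freely on $P_n=\prod_{i\le n}(S^{d_i}\times S^{d_i})$. With compatible basepoints $p_n\in P_n$, put
\[
A_n=\big\{(b,g,f)\in B_n\oplus C([0,1],M_{\Omega_n})\oplus C(P_n,M_{\Omega_n})^{\Gamma_n}:\ g(0)=b(0),\ g(1)=f(p_n)\big\}.
\]
This is again a block. Its groupoid is obtained by gluing those of the three summands along two finite orbits, and near each glued orbit it is the product of a space with $\Omega_n\times\Omega_n$. We call the orbits of $B_n$ \emph{old} and the other orbits \emph{new}.

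Let $q_n\colon A_n\to B_n$ be the first projection, and let $J_n$ be its kernel. By Morita invariance, $K_*(J_n)$ is the reduced $K$-theory of $P_n/\Gamma_n$. This is finite, because even-dimensional real projective spaces are rationally acyclic.

Choose a pointwise continuous path $(e_t)_{t\in[0,1]}$ of homomorphisms $A_n\to M_{\Omega_n}$ as follows. It starts at $(b,g,f)\mapsto g(0)$, runs through the evaluations of $g$, and then runs through all evaluations of $f$ along a space-filling path in $P_n$. For $a=(b,g,f)$ and $t\in[0,1]$, let $\theta_n^t(a)\in B_n$ agree with $b$ outside the part $|x|\le3$ of the cell, and put
\[
\theta^t_n(a)(x)=\begin{cases}b(0),&|x|\le1,\\ e_{t(1-|2|x|-3|)}(a),&1\le|x|\le2,\\ b((|x|-2)x),&2\le|x|\le3.\end{cases}
\]
These maps form a homotopy of monomial maps. The map $\theta_n:=\theta_n^1$ is injective, since every orbit of $A_n$ occurs as a constituent. Also $\theta_n^0=\kappa_nq_n$, where $\kappa_n$ is an endomorphism of $B_n$ homotopic to the identity.

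\subsection{The connecting maps and the order of the choices}
Suppose that stage $n$ is complete. Choose an even integer $m_n\ge2$ annihilating $K_*(J_n)$, and let $S_n$ be the $H$-set of Lemma~\ref{lem:brauer} for $m_n$. Fix finitely many nonzero positive \emph{tests} in $A_n$, to be specified in Section~\ref{sec:limit}. Choose $\xi_n\colon B_n\to B_{n+1}$ so far along the initial system that:
\begin{enumerate}[label=(\roman*)]
\item every orbit of $B_{n+1}$ has at least $|S_n|+2$ constituents in the part $|x|<1$ of the cell;
\item in every orbit of $B_{n+1}$, the constituents in the part $|x|\le3$ contain a proportion less than $2^{-n}$ of the points;
\item $\xi_n\theta_n(a)$ is full in $B_{n+1}$ for every test $a$;
\item there is a unital homomorphism $\iota\colon Z_{2,3}\to B_{n+1}$ whose image commutes with $\xi_n(B_n)$.
\end{enumerate}
This is possible. As $B$ is simple and unital, every nonzero element of $B_n$ eventually becomes full. This gives (iii), and it gives (i) when applied to $|S_n|+2$ functions with disjoint supports in the unit ball. For (ii), take a positive contraction $h$ supported in the cell and equal to $1$ for $|x|\le3$. By compactness, its maximum over the traces of later blocks tends to its maximum over $T(B)$, which is less than $2^{-n}$. Condition (iv) is Lemma~\ref{lem:initial}(b).

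Next choose a $2^{-n-1}$-small cell of $B_{n+1}$, with set of sheets $\Omega_{n+1}$. In the orbit at its origin select $|S_n|$ of the constituents provided by (i). This gives decompositions
\[
\Omega_{n+1}=(\Omega_n\times S_n)\sqcup\Omega'_n,\qquad(\xi_n\theta^t_n(a))(0)=(b(0)\otimes1_{S_n})\oplus\rho^t_n(a),
\]
where $\rho_n^t(a)$ still contains at least two copies of $b(0)$. Let $\Gamma_{n+1}=\Gamma_n\times H$ act on $\Omega_n\times S_n$ by the product action and \emph{trivially} on $\Omega_n'$. Finally choose an even integer
\begin{equation}\label{eq:dim}
d_{n+1}\ge(n+1)\,|\Omega_{n+1}|^2 .
\end{equation}
This completes stage $n+1$.

Define $\Phi^t_n(a)=(\xi_n\theta_n^t(a),g',f')\in A_{n+1}$ by
\begin{equation}\label{eq:Phi}
\begin{aligned}
g'(u)&=\big(g(\max\{0,2u-1\})\otimes1_{S_n}\big)\oplus\rho_n^t(a),\\
f'(p,p')&=(f(p)\otimes1_{S_n})\oplus\rho_n^t(a),
\end{aligned}
\end{equation}
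where $p\in P_n$ and $p'\in S^{d_{n+1}}\times S^{d_{n+1}}$. The function $f'$ is equivariant, and both gluing conditions hold. The map $\Phi_n:=\Phi_n^1$ is monomial and injective. Put $A_\infty=\varinjlim(A_n,\Phi_n)$.

%======================================================================
\section{The stably finite case: identifying the limit}\label{sec:limit}

\begin{proposition}\label{prop:iso}
The tests can be chosen so that $A_\infty\cong A$.
\end{proposition}

\begin{proof}
As a limit of blocks, $A_\infty$ is unital, separable and nuclear and satisfies the UCT. We verify the remaining hypotheses of the classification theorem and compute the invariant.

\emph{Step 1: simplicity.} In each $A_k$ fix a sequence of nonzero positive elements such that every nonzero ideal contains one of them. At stage $n$ take as tests the images of the first $n$ terms of these sequences for $k\le n$.

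Let $a$ be a test. By (iii), $\Phi_n(a)$ is nonzero on every old orbit. It is also nonzero on every new orbit, because each constituent of $(\xi_n\theta_n(a))(0)$ still occurs in $\rho^1_n(a)$. Hence $\Phi_n(a)$ is full. Every nonzero ideal of $A_\infty$ meets some $A_k$ nontrivially, so it contains a full element.

\emph{Step 2: $K$-theory.} We may replace $\Phi_n$ by the homotopic map $\Phi_n^0$. It maps $J_n$ into $J_{n+1}$ and induces $\xi_n\kappa_n\simeq\xi_n$ on the quotients. For $a\in J_n$ we have $\rho_n^0(a)=0$ and $g(0)=0$. We may therefore replace $1_{S_n}$ in \eqref{eq:Phi} by any matrix commuting with $H$. By Lemma~\ref{lem:brauer}, $\Phi^0_n|_{J_n}$ factors through the map $J_n\to J_n\otimes M_{m_n}$, $a\mapsto a\otimes1$, which is zero on $K$-theory.

Thus $\varinjlim K_*(J_n)=0$. By the six-term sequences, the maps $q_n$ induce an isomorphism $K_*(A_\infty)\cong K_*(B)$ preserving the unit class.

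\emph{Step 3: traces.} The tracial states of a block form the closed convex hull of the normalized traces $\tr_O$ of its orbits. Define a unital positive map $L_n\colon B_n\to A_n$ by
\[
L_n(b)=\big(b,\ u\mapsto(1-u)b(0)+u\,\tr(b(0))1,\ \tr(b(0))1\big).
\]
Then $q_nL_n=\id$. The functional $\tr_O\circ L_n$ is $\tr_O$ if $O$ is old, and is $b\mapsto\tr(b(0))$ if $O$ is new. Hence $\Psi_n=L_{n+1}\xi_nq_n$ pulls tracial states back to tracial states. The maps $(\tau_n)\mapsto(\tau_nL_n)$ and $(\tau'_n)\mapsto(\tau'_nq_n)$ are mutually inverse affine homeomorphisms between $\varprojlim(T(A_n),\Psi_n^*)$ and $T(B)$.

For an orbit $O$ of $A_{n+1}$, the traces $\tr_O\Phi_n$ and $\tr_O\Psi_n$ differ only on the constituents counted in (ii). Therefore
\[
\|\tau\Phi_n-\tau\Psi_n\|\le2^{1-n}\qquad(\tau\in T(A_{n+1})).
\]
These bounds are summable. So for a $\Phi$-compatible sequence $(\tau_n)$ the norm limits $\lim_l\tau_l\Psi_{l-1}\cdots\Psi_n$ exist, uniformly in the sequence, and form a $\Psi$-compatible sequence. This defines an affine homeomorphism between the two inverse limits; its inverse is obtained by exchanging $\Phi$ and $\Psi$ \cite[Lemma~8.7]{IR}. Thus $T(A_\infty)\cong T(B)$.

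\emph{Step 4: the pairing.} A projection over $A_n$ has the same rank on all new orbits as at the origin of the cell. Hence $\tau$ and $\tau L_nq_n$ agree on $K_0(A_n)$ for every $\tau\in T(A_n)$. Since $q_{n+1}\Phi_n\simeq\xi_nq_n$, it follows that $\tau\Phi_n$ and $\tau\Psi_n$ agree on $K_0(A_n)$ for every $\tau\in T(A_{n+1})$. So the identifications of Steps~2 and~3 respect the pairing.

\emph{Step 5: a dimension drop algebra in the commutant.} We extend the map $\iota$ of (iv) to a unital homomorphism $Z_{2,3}\to A_{n+1}$ commuting with $\Phi_n(A_n)$. Write
\[
(\xi_n\theta_n(a))(0)=(b(0)\otimes1_N)\oplus\rho'(a),
\]
where $\rho'$ does not contain the irreducible representation $a\mapsto b(0)$. Then $\C^N=\C[S_n]\oplus\C^{N'}$ with $N'\ge2$. By Schur's lemma, $\iota(z)(0)=(1\otimes\iota_0(z))\oplus\iota'(z)$, where $\iota_0\colon Z_{2,3}\to M_N$ is unital and $\iota'$ commutes with $\rho'$.

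Since $m_n$ is even, $Z_{2,3}$ has a unital representation on $\C[S_n]$ which factors through $M_2$ and commutes with $H$. Let $\iota_1$ be its direct sum with any unital representation on $\C^{N'}$. By (Z4), join $\iota_0$ to $\iota_1$ by a path $(\iota_u)$. Put
\[
g_z(u)=(1\otimes\iota_{\min\{2u,1\}}(z))\oplus\iota'(z).
\]
The matrix $g_z(1)$ commutes with $\Gamma_{n+1}$, so it defines a constant equivariant function $f_z$. Then $z\mapsto(\iota(z),g_z,f_z)$ is a unital homomorphism into $A_{n+1}$.

It commutes with $\Phi_n(a)$. Indeed, for $u\le\frac12$ the matrix $g'(u)$ in \eqref{eq:Phi} is $(b(0)\otimes1_N)\oplus\rho'(a)$. On the remaining new orbits only the summand $b(0)\otimes1_{S_n}$ changes, and only in its first tensor factor, while $\iota_1$ respects the decomposition of $\C^N$.

\emph{Step 6: $\JS$-stability.} The images of $Z_{2,3}$ obtained at stages $n,n+1,\dots$ commute with one another and with $A_n$. By (Z1), the commutant of $A_n$ in $A_\infty$ contains $\JS$ unitally. By (Z2), $A_\infty$ is $\JS$-stable. Classification now gives $A_\infty\cong A$.
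\end{proof}

%======================================================================
\section{The stably finite case: the obstruction and the proof}\label{sec:finiteproof}

\begin{theorem}[Stably finite case]\label{thm:finite}
There is a minimal amenable principal groupoid $G$ with compact unit space $X$ such that $C^*(G)\cong A$ and the following holds. For every $m\ge0$ and $\varepsilon>0$ there are a compact set $K$ and an open set $V\supset K$ with $\mu(V)<\varepsilon$ for all invariant probability measures $\mu$, and
\[
K\not\prec_mX\setminus K .
\]
In particular $G$ does not have $m$-comparison for any $m$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:limit} and~\ref{prop:iso}, $A\cong A_\infty=C^*_r(G)$ with $G$ principal. Since $A$ is simple and nuclear, $G$ is minimal and amenable. Increasing $m$ only strengthens the assertion, so assume that $2^{1-m}<\varepsilon$. Let $K\subset X$ be the preimage of the closed set $P_m\times_{\Gamma_m}\Omega_m$ of units of $A_m$.

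\emph{Step 1: $K$ is small.} The diagonal element $h=(0,u\mapsto u1,1)\in A_m$ equals $1$ on $K$. By (ii), $\tr_O\Phi_m(h)\le2^{-m}$ for every orbit $O$ of $A_{m+1}$. So $\tau(h)\le2^{-m}$ for every $\tau\in T(A_\infty)$, and we may take $V=\{h>\frac12\}$.

\emph{Step 2: the sheets over $K$.} Let $n\ge m$. By \eqref{eq:Phi} and induction, whether a unit $[p,\omega]\in P_n\times_{\Gamma_n}\Omega_n$ lies over $P_m\times_{\Gamma_m}\Omega_m$ depends only on $\omega$. Let $V_n$ be the set of those $\omega$ for which it does, and put $U_n=(\Omega_n\setminus V_n)\times\{0,\dots,m\}$. These are $\Gamma_n$-sets, with $V_m\neq\emptyset=U_m$. Moreover
\begin{equation}\label{eq:UV}
V_{n+1}=(V_n\times S_n)\sqcup V_n',\qquad U_{n+1}=(U_n\times S_n)\sqcup U_n',
\end{equation}
where $\Gamma_{n+1}$ acts trivially on $V_n'$ and $U_n'$.

Let $\Delta_n\subset\R^{U_n\times V_n}$ be the set of nonnegative matrices in which every column has sum $1$ and every row has at most one nonzero entry. Note that $\Delta_m=\emptyset$.

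\emph{Step 3: there is no $\Gamma_n$-map $P_n\to\Delta_n$.} Identify the free orbit of $S_n$ with $H$, and define a linear map $\pi\colon\R^{U_{n+1}\times V_{n+1}}\to\R^{U_n\times V_n}$ by
\[
(\pi w)(u,v)=\tfrac14\sum_{h,h'\in H}w\big((u,h),(v,h')\big).
\]
It is $\Gamma_n$-equivariant, and invariant under the last factor $H$ of $\Gamma_{n+1}$.

We claim that $\pi w\in\Delta_n$ whenever $w\in\Delta_{n+1}$ is fixed by $H$. Suppose that a row of $w$ has its nonzero entry in the column $(v,h')$. Then the stabilizer of that row in $H$ fixes $(v,h')$, so it is trivial. By \eqref{eq:UV} the row belongs to $U_n\times H$, as $S_n$ has only one free orbit. Hence the columns of $\pi w$ have sum $1$. By invariance, $(\pi w)(u,v)=\sum_{h'}w((u,1),(v,h'))$, which is nonzero for at most one $v$. This proves the claim.

Put $W_m=0$ and $W_{n+1}=W_n\oplus R_{n+1}$, where $R_{n+1}$ is the orthogonal complement of the $H$-fixed vectors in $\R^{U_{n+1}\times V_{n+1}}$. Define equivariant linear maps $\eta_n\colon\R^{U_n\times V_n}\to W_n$ by $\eta_m=0$ and
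\[
\eta_{n+1}(w)=\Big(\eta_n(\pi w),\ w-\tfrac14\sum_{h\in H}hw\Big).
\]
By the claim and induction, $\eta_n$ has no zero on $\Delta_n$.

Each character in $R_l$ is nontrivial on the $l$th factor of $\Gamma_n$ and trivial on all later factors. Also $\dim R_l\le(m+1)|\Omega_l|^2\le d_l$ by \eqref{eq:dim}. By Lemma~\ref{lem:BU}, every continuous equivariant map $P_n\to W_n$ has a zero. So there is no continuous equivariant map $P_n\to\Delta_n$.

\emph{Step 4: a subequivalence would give such a map.} Suppose that $K\prec_mX\setminus K$, witnessed by $k$ bisections with colours $c(i)$. Choose contractions $v_i\in C_c(G)$, supported in these bisections, with $\max_iv_i^*v_i=1$ on $K$. For $d\in C(X)$ the elements $v_idv_i^*$ and $v_i^*dv_i$ lie in $C(X)$. Further, $v_i^*dv_j=0$ for $i\neq j$ of the same colour, and $v_iv_i^*$ vanishes on $K$.

Put $\delta=\frac1{10}$. Choose $n\ge m$ and contractions $a_i\in A_n$ with $\|a_i-v_i\|<\delta/2$. Let $d\in A_n$ be a diagonal contraction. Then $a_ida_i^*$ and $a_i^*da_i$ are within $2\delta$ of their images under $\EE$, and $\|a_i^*da_j\|\le\delta$ for $i\ne j$ of the same colour. On $K$ we have $\EE(a_ia_i^*)\le\delta$ and $\max_i\EE(a_i^*a_i)\ge1-\delta$.

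Fix $p\in P_n$, and write $a_i(y,x)$ for the matrix entries of $a_i$ at $p$. Every unit of $A_n$ lifts to $X$, and $d$ can be chosen to be any diagonal matrix unit at $p$. We obtain the following.
\begin{itemize}
\item For $x\in V_n$ there are $i$ and $y$ with $|a_i(y,x)|^2\ge1-3\delta$. Indeed, some column $\zeta=a_i(\cdot,x)$ has $\|\zeta\|^2\ge1-\delta$, and $\zeta\zeta^*$ is within $2\delta$ of its diagonal.
\item For $y\in V_n$ we have $|a_i(y,x)|^2\le\delta$.
\item For $x\ne x'$ and $c(i)=c(j)$ we have $|a_i(y,x)|\,|a_j(y,x')|\le2\delta$.
\end{itemize}
For $(y,c)\in U_n$ and $x\in V_n$ put
\[
w_p\big((y,c),x\big)=\sum_{i:\,c(i)=c}\big(|a_i(y,x)|^2-\tfrac12\big)_+ .
\]
By the first two items every column of $w_p$ is nonzero. By the third, every row has at most one nonzero entry. Normalizing the columns gives a continuous equivariant map $P_n\to\Delta_n$, contrary to Step~3.
\end{proof}

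%======================================================================
\part*{Part III: The cases without invariant measures}

The notation of Part~II is not used in this part.

\section{The cases without invariant measures: the groupoid}\label{sec:groupoid}

The units of our groupoid are paths in a graph with countably many types of edges. Adding an edge to a path will require the choice of a sheet in a finite covering, so it is possible locally but not globally. We construct first the space $Y$ of vertex labels, then the path space $X$, and then the groupoid.

\subsection{The two cases}
Let $\Lambda=\bigoplus_{i\ge1}\Z/2$, written multiplicatively with generators $g_i$, and let $\sigma$ be the endomorphism $g_i\mapsto g_{i+1}$. For $k\ge0$ put
\[
\Lambda_k=\langle g_i:i\le k\rangle,\qquad\Lambda^k=\langle g_i:i>k\rangle .
\]
We define positive integers $n_k,N_k,a_k,d_k$ recursively. Put
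\begin{equation}\label{eq:N}
n_0=1,\qquad n_k=1+n_{k-1}\sum_{j<k}2^{j+a_j},\qquad N_k=2^kn_k ,
\end{equation}
and choose $a_k,d_k$ according to one of two rules.
\begin{itemize}
\item \emph{Case (T), tori:} $a_k=N_k$ and $d_k=1$.
\item \emph{Case (S), spheres:} $a_k=1$ and $d_k=2N_k$.
\end{itemize}
For $j\ge0$ let $H_j=\langle g_{j+1},\dots,g_{j+a_j}\rangle$ act on $\widetilde M_j=(S^{d_j})^{a_j}$ by antipodal maps, with quotient $M_j$. Write $\sigma_j=\sigma^{a_j}$, so that
\[
\Lambda=\Lambda_j\oplus H_j\oplus\sigma_j(\Lambda^j).
\]
For $j<k$ put $k[j]=\max\{j,k-a_j\}$. Then $j\le k[j]<k$.

\subsection{The space of labels}
For a compact metrizable space $Z$, let $D_j(Z)$ be the space of pairs $(m,f)$, where $m\in M_j$ and $f$ is a map from the fibre of $\widetilde M_j$ over $m$ to $Z$. This is the bundle $\widetilde M_j\times_{H_j}Z^{H_j}$ over $M_j$. The group $H_j$ acts on it by permuting the arguments of $f$.

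We construct compact metrizable $\Lambda$-spaces $Y_k$ on which $\Lambda^k$ acts trivially, equivariant projections $Y_{k+1}\to Y_k$ with equivariant sections, and points $z_k\in Y_k$. For $l\ge j$ let $Z_{j,l}\subset Y_l$ be the preimage of $z_j$; it is invariant under $\Lambda^j$. Let $Y_0$ be a point, and put
\[
Y_k=\prod_{j<k}\Map\big(\Lambda_j,D_j(Z_{j,k[j]})\big).
\]
On the $j$th factor, $\Lambda_j$ translates the argument and $H_j$ acts on $D_j$. For $\lambda\in\Lambda^j$, the element $\sigma_j(\lambda)$ acts as $\lambda$ on the values of $f$.

We check that $g_i$ acts trivially for $i>k$. If $g_i\in H_j$, then $k[j]=j$ and $Z_{j,j}$ is a point. Otherwise $g_i$ acts on the $j$th factor as $g_{i-a_j}\in\Lambda^{k[j]}$, which is trivial by induction.

The projection $Y_{k+1}\to Y_k$ forgets the last factor $\Map(\Lambda_k,M_k)$ and applies the earlier projections to the values of $f$. Its section applies the earlier sections and puts a fixed constant function in the last factor.

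The space $Y_k$ is known before $z_k$ is chosen. We can therefore arrange that, for every $k$ and every nonempty open subset of $Y_k$, infinitely many $z_j$ project into that subset.

Let $Y=\varprojlim Y_k$, and let $Z_j\subset Y$ be the preimage of $z_j$. Every nonempty open subset of $Y$ contains infinitely many $Z_j$. Since $k[j]\to\infty$ as $k\to\infty$,
\begin{equation}\label{eq:Y}
Y=\prod_{j\ge0}\Map\big(\Lambda_j,D_j(Z_j)\big).
\end{equation}
Write $(m_j(y),f_{j,y})$ for the value at $1\in\Lambda_j$ of the $j$th coordinate of $y$. The map $m_j$ is invariant under $\Lambda^j$ and factors through $Y_{j+1}$. Moreover
\begin{equation}\label{eq:f}
f_{j,hy}(hs)=f_{j,y}(s)\quad(h\in H_j),\qquad f_{j,\sigma_j(\lambda)y}=\lambda f_{j,y}\quad(\lambda\in\Lambda^j).
\end{equation}

\subsection{The space of paths}
Let $W$ be a compact metrizable $\Lambda$-space with an equivariant map $\rho\colon W\to Y$. We also write $m_j$ for $m_j\circ\rho$. Put
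\[
\Theta_j(W)=\Lambda_j\times\big((W\times_{M_j}\widetilde M_j)/H_j\big),
\]
where $H_j$ acts diagonally. Let $\Lambda_j$ translate the first coordinate, and define
\[
\lambda(b,[x,s])=(b,[\sigma_j(\lambda)x,s])\quad(\lambda\in\Lambda^j),\qquad\rho(b,[x,s])=b\,f_{j,\rho(x)}(s).
\]
By \eqref{eq:f}, the new map $\rho$ is well defined and equivariant.

Let $\Theta(W)=Y\sqcup\bigsqcup_j\Theta_j(W)$, with $\rho=\id$ on $Y$. We topologize it so that each $\Theta_j(W)$ is compact open, and so that the basic neighbourhoods of $y\in Y$ are the sets $\rho^{-1}(O)\setminus\bigcup_{j\le l}\Theta_j(W)$, for $O\ni y$ open and $l\ge0$. Then $\Theta(W)$ is a closed subspace of the product of $Y$ with the one-point compactification of $\bigsqcup_j\Theta_j(W)$. So it is again a compact metrizable $\Lambda$-space over $Y$.

The construction $\Theta$ is functorial and commutes with inverse limits. Let $X$ be the inverse limit of the spaces $\Theta^n(Y)$ along the maps $\Theta^n(\rho)$. Then
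\[
X=\Theta(X)=Y\sqcup\bigsqcup_j\Theta_j(X).
\]
Points of $Y$ have \emph{length} $0$, and the length of $(b,[x,s])$ is that of $x$ plus one; it may be infinite. Points of finite length are dense, because the inclusion $\Theta^n(Y)\subset\Theta^n(X)=X$ is a section of the projection $X\to\Theta^n(Y)$.

Let $X_j\subset\Theta_j(X)$ be the compact open set where $b=1$. Since $\rho(X_j)\subset Z_j$,
\begin{equation}\label{eq:dense}
\text{every neighbourhood in $X$ of a point of $Y$ contains infinitely many $X_j$.}
\end{equation}
Since $H_j$ acts freely on $\widetilde M_j$, for $(b,[x,s])\in\Theta_j(X)$ we also have
\begin{equation}\label{eq:stab}
\lambda\text{ fixes }(b,[x,s])\iff\lambda\in\Lambda^j\text{ and }\sigma_j(\lambda)\text{ fixes }x .
\end{equation}

\subsection{The groupoid}
Let $b\in\Lambda_j$, and let $s$ be a continuous section of $\widetilde M_j\to M_j$ over an open set $O$. The \emph{step}
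\[
\beta_{b,s}(x)=(b,[x,s(m_j(x))]),
\]
of \emph{type} $j$, is a homeomorphism of $\{x\in X:m_j(x)\in O\}$ onto the open part of $bX_j$ where the last coordinate lies over $O$. For $b'\in\Lambda_j$, $\lambda\in\Lambda^j$ and $h\in H_j$ we have
\begin{equation}\label{eq:rel}
b'\beta_{b,s}=\beta_{b'b,s},\qquad\lambda\beta_{b,s}=\beta_{b,s}\sigma_j(\lambda),\qquad\beta_{b,hs}=\beta_{b,s}h .
\end{equation}
Let $G$ be the groupoid of germs of the pseudogroup generated by $\Lambda$ and the steps.

\begin{proposition}\label{prop:G}
$G$ is second countable, Hausdorff, minimal, effective and amenable, and it has no invariant probability measure. No element $\lambda\neq1$ of $\Lambda$ has a trivial germ.
\end{proposition}

\begin{proof}
As a groupoid of germs, $G$ is \'etale and effective. It is second countable because countably many steps give all germs of steps.

\emph{Normal forms.} Let $\PP_n\subset G$ be the open set of germs of maps $\beta_1\cdots\beta_n\lambda$, where the $\beta_i$ are steps and $\lambda\in\Lambda$. By \eqref{eq:rel}, $\PP_n$ is invariant under $\Lambda$ on both sides. Also by \eqref{eq:rel}, two germs of steps with the same range differ on the right by an element of $\Lambda$. By induction the same holds for two elements of $\PP_n$ with the same range. Hence $G=\bigcup_{m,n}\PP_m\PP_n^{-1}$.

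\emph{Germs of $\Lambda$.} Suppose that $\lambda\ne1$ fixes a nonempty open set pointwise. That set contains a point of finite length. Applying \eqref{eq:stab} repeatedly, we find $\lambda'\neq1$ which fixes a neighbourhood of a point of $Y$ pointwise. By \eqref{eq:dense}, this neighbourhood contains some $X_j$ with $\lambda'\in\Lambda_j$. This contradicts \eqref{eq:stab}.

\emph{Hausdorffness.} It suffices to show that the unit space is closed. Let $\alpha\in\PP_m$ and $\alpha'\in\PP_n$ have the same source $x$, and suppose that $\alpha\alpha'^{-1}$ is a limit of units. Then representatives of $\alpha$ and $\alpha'$ agree on nonempty open sets arbitrarily near $x$. Comparing finite lengths gives $m=n$, and continuity gives $r(\alpha)=r(\alpha')$. Hence $\alpha=\alpha'\lambda$, where $\lambda$ fixes a nonempty open set pointwise. So $\lambda=1$.

\emph{Minimality.} Every orbit meets every $X_j$. By \eqref{eq:dense} its closure contains $Y$, and hence all points of finite length. These are dense.

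\emph{Amenability.} Assigning $m-n$ to $\PP_m\PP_n^{-1}$ defines a continuous cocycle $G\to\Z$, since this number is the change in length at nearby points of finite length. Its kernel is the increasing union of the open subgroupoids $G_N=\bigcup_{n\le N}\PP_n\PP_n^{-1}$.

The set $X^{\ge n}$ of points of length at least $n$ is open and $G_N$-invariant, and $r\colon\PP_n\to X^{\ge n}$ is a principal $\Lambda$-bundle. Thus $\PP_N$ is an equivalence between the restriction of $G_N$ to $X^{\ge N}$ and $X\rtimes\Lambda$. Likewise, for $n<N$, the arrows of $\PP_n$ with source in $Y$ form an equivalence between the restriction to $X^{\ge n}\setminus X^{\ge n+1}$ and $Y\rtimes\Lambda$.

The group $\Lambda$ is amenable. Amenability is preserved by equivalence, by increasing open unions, and by gluing an open invariant set to its complement \cite{ADR}. It also passes from the kernel of a continuous $\Z$-valued cocycle to the whole groupoid \cite{RW}. So $G$ is amenable.

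\emph{Invariant measures.} Partition $M_j$ into finitely many Borel sets, each lying in the domain of a section. The corresponding steps with $b=1$ map the pieces of $X$ bijectively onto the pieces of $X_j$. An invariant probability measure would therefore give mass $1$ to each of the disjoint sets $X_j$.
\end{proof}

%======================================================================
\section{The cases without invariant measures: the obstruction and the proof}\label{sec:tracelessproof}

Let $P\subset Y\subset X$ be the set of labels fixed by $\Lambda$. Every arrow with source $c\in P$ lies in some $\PP_n$, and by Proposition~\ref{prop:G} the isotropy group at $c$ is $\Lambda$. We describe the orbits of these points, and then the coverings of $P$ formed by the arrows.

\subsection{The orbits of the fixed labels}
We recursively define continuous maps $u\colon P\to X$, called \emph{branches}. Each has a \emph{state} $k\ge0$ with the following property.
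\begin{itemize}
\item[(B)] The stabilizer of $u(c)$ in $\Lambda$ is $\Lambda^k$, and the image of $\rho(u(c))$ in $Y_k$ does not depend on $c$.
\end{itemize}
The inclusion $u_0\colon P\to X$ is a branch of state $0$. Let $u$ be a branch of state $k$. Its \emph{children of type $j$} are the maps
\[
u'(c)=(b,[u(c),s]),\qquad b\in\Lambda_j,\quad s\in\widetilde M_j\text{ over }m_j(u(c)),
\]
understood as follows.
\begin{itemize}
\item If $j\ge k$, we call the pair $(u,j)$ \emph{live}. Then $H_j$ fixes $u(c)$, so $u'(c)$ does not depend on $s$. There are $2^j$ such children, and they have state $j$.
\item If $j<k$, we call the pair $(u,j)$ \emph{frozen}. Then $m_j(u(c))$ is constant by (B), and we take $s$ constant. There are at most $2^{j+a_j}$ such children, and they have state $k[j]$.
\end{itemize}
The first half of (B) for $u'$ follows from \eqref{eq:stab}. In the live case, the image of $\rho(u'(c))$ in $Y_j$ is $bz_j$. In the frozen case, its image in $Y_{k[j]}$ is determined by that of $\rho(u(c))$ in $Y_k$. So (B) holds for $u'$.

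\begin{lemma}\label{lem:branches}
Let $\UU$ be the set of branches.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $c\in P$, the map $u\mapsto u(c)$ is a bijection from $\UU$ onto the orbit of $c$.
\item For every finite set $E$ of live pairs, the map
\[
P\to\prod_{(u,j)\in E}M_j,\qquad c\mapsto\big(m_j(u(c))\big)_{(u,j)\in E},
\]
has a continuous section.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every point of the orbit is reached from $c$ by steps, so the map is onto. By \eqref{eq:rel} and induction, $\UU$ is invariant under $\Lambda$. Suppose that children of $u_1$ and $u_2$, formed with lifts $s_1$ and $s_2$, agree at $c$. Then they have the same $j$ and $b$, and $(u_2(c),s_2)=h(u_1(c),s_1)$ for some $h\in H_j$. By induction on the length, $u_2=hu_1$. So the two children agree everywhere.

(b) For $u$ of state $k$, let $Q_u$ be the set of $y\in Y$ which are fixed by $\Lambda^k$ and have the same image in $Y_k$ as $\rho\circ u$. The equivariant sections $Y_l\to Y_{l+1}$ show that $Q_u$ is nonempty. Also $Q_{u_0}=P$. By \eqref{eq:Y}, a point $y\in Q_u$ amounts to the following data, which may be chosen independently.
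\begin{itemize}
\item For $j\ge k$ and $\lambda\in\Lambda_k$: the point $m_j(\lambda y)\in M_j$, and the value of $f_{j,\lambda y}$, which is a constant function. This value ranges over $Q_{u'}$, where $u'$ is the child of $\lambda u$ of type $j$ with $b=1$.
\item For $j<k$, $\lambda\in\Lambda_j$, and one point $s$ from each orbit of $H_j\cap\Lambda^k$ in the fibre over the prescribed point $m_j(\lambda y)$: the value $f_{j,\lambda y}(s)$. It ranges over $Q_{u'}$, where $u'=(1,[\lambda u,s])$.
\end{itemize}
These $u'$ represent each $\Lambda$-orbit of children of members of $\Lambda u$ exactly once. Indeed, $(1,[\lambda u,s])$ and $(1,[\lambda'u,s'])$ lie in the same orbit exactly when $s'=hs$ and $\lambda'\in\lambda h\,\sigma_j(\Lambda^j)\Lambda^k$ for some $h\in H_j$. Similarly, the first item lists each live pair $(v,j)$ with $v\in\Lambda u$ exactly once.

Iterate this decomposition $n$ times, starting at $u_0$. It expresses $P$ as a product of nonempty spaces $Q_{u'}$ and of one copy of $M_j$ for each live pair $(v,j)$ with $v$ of length less than $n$. The coordinate in that copy is $m_j\circ v$. This gives (b).
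\end{proof}

\subsection{The coverings formed by the arrows}
For $u\in\UU$ let $T_u$ be the set of arrows from $c$ to $u(c)$, for $c\in P$. It is closed in $G$. Composing steps gives continuous local sections of $T_u\to P$. Hence $T_u$ is a principal $\Lambda$-bundle over $P$, and it is open among the arrows with source in $P$. By Lemma~\ref{lem:branches}(a), the $T_u$ partition these arrows. For a character $\chi\colon\Lambda\to\{\pm1\}$ let $\ell_u^\chi=T_u\times_\chi\R$ be the associated real line bundle over $P$.

\begin{lemma}\label{lem:euler}
Let $\UU'\subset\UU\setminus\{u_0\}$ be finite. There is a map from a finite product of real projective spaces to $P$ along which the following bundle pulls back to a bundle with nonzero top Stiefel--Whitney class:
\begin{itemize}
\item in Case \textup{(T)}, $\bigoplus_{u\in\UU'}\ell_u^{\chi_u}$, for suitable characters $\chi_u$;
\item in Case \textup{(S)}, $\bigoplus_{u\in\UU'}(\ell_u^\chi\oplus\ell_u^\chi)$, where $\chi(g_i)=-1$ for all $i$.
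\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: passing to a child.} Let $\alpha(u)$ be the sum of the numbers $a_j$ over the steps leading to $u$. If $u$ has state $k$, then \eqref{eq:rel} and induction give
\begin{equation}\label{eq:commute}
\lambda\gamma=\gamma\,\sigma^{\alpha(u)}(\lambda)\qquad(\gamma\in T_u,\ \lambda\in\Lambda^k).
\end{equation}
Let $u'$ be a child of $u$ of type $j$. If $(u,j)$ is frozen, composition with a single step identifies $T_u$ with $T_{u'}$. So $\ell_{u'}^\chi\cong\ell_u^\chi$ for every $\chi$.

If $(u,j)$ is live, the arrows of $T_{u'}$ are the products $\beta_{b,s}\gamma$, with $\gamma\in T_u$ and $s$ a lift of $m_j(u(c))$. By \eqref{eq:rel} and \eqref{eq:commute}, $\beta_{b,hs}\gamma=\beta_{b,s}\gamma\,\sigma^{\alpha(u)}(h)$ for $h\in H_j$. Therefore, for every $\chi$,
\begin{equation}\label{eq:line}
\ell_{u'}^\chi\cong\ell_u^\chi\otimes(m_j\circ u)^*\big(\widetilde M_j\times_{\chi\circ\sigma^{\alpha(u)}}\R\big).
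\end{equation}

\emph{Step 2: counting.} For each $u\in\UU'$ fix a chain of successive children from $u_0$ to $u$. Its first pair is live, because $u_0$ has state $0$. Let $e(u)$ be its last live pair.

Frozen pairs lower the state. By \eqref{eq:N} and induction, a branch of state $k$ therefore has at most $n_k$ descendants, itself included, which are reached through frozen pairs only. So a live pair $(v,j)$ equals $e(u)$ for at most $2^jn_j=N_j$ branches $u$.

\emph{Step 3: the top class.} Let $E$ be the finite set of live pairs in the chosen chains, and pull back along the section of Lemma~\ref{lem:branches}(b). The cohomology of its domain has generators $t_{e,\nu}$, where $e=(v,j)\in E$ and $1\le\nu\le a_j$. Order them compatibly with the length of $v$.

In Case (S), \eqref{eq:line} shows that $w_1(\ell_u^\chi)$ is $t_{e(u),1}$ plus earlier variables. Each line bundle is taken twice, and $d_j=2N_j$. So Lemma~\ref{lem:BU} applies.

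In Case (T) we have $a_j=N_j$. Assign distinct indices $\nu(u)\le a_j$ to the branches $u$ with $e(u)=(v,j)$. Let $\chi_u$ be $-1$ on $g_{j+\nu(u)+\alpha(v)}$ and $1$ on the other generators. By \eqref{eq:line}, $w_1(\ell_u^{\chi_u})$ is $t_{e(u),\nu(u)}$ plus earlier variables. No variable occurs twice in this way, so Lemma~\ref{lem:BU} applies again.
\end{proof}

\subsection{The proof}

\begin{theorem}[Cases without invariant measures]\label{thm:traceless}
In both cases $X\not\prec_0X\setminus Y$, so $G$ does not have dynamical comparison. In Case \textup{(T)}, $C^*(G)$ is a UCT Kirchberg algebra. In Case \textup{(S)}, it is finite but not stably finite.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:G} and Section~\ref{ss:conv}, $C^*(G)$ is unital, simple, separable and nuclear, satisfies the UCT, and has no tracial state.

For $a\in C_c(G)$ and a character $\chi$ of $\Lambda$, put
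\[
a^\chi(\gamma)=\sum_{\lambda\in\Lambda}\chi(\lambda)\,a(\gamma\lambda)
\]
for arrows $\gamma$ with source in $P$. On $T_u$ this is a continuous $\chi$-equivariant function, that is, a section of $\ell_u^\chi\otimes\C$. It is real if $a$ is real. The support of $a$ meets only finitely many $T_u$.

\emph{Failure of comparison.} Suppose that bisections $W_1,\dots,W_k$ witness $X\prec_0X\setminus Y$. Choose a nonnegative $a\in C_c(\bigcup_iW_i)$ such that every unit is the source of an arrow at which $a$ is positive. Let $\UU'$ be the finite set of $u$ such that $T_u$ meets the support of $a$. Then $u_0\notin\UU'$, since the ranges $r(W_i)$ avoid $Y$.

The range map is injective on $\bigcup_iW_i$. So each fibre of $T_u$ contains at most one arrow at which $a$ is nonzero, and no cancellation occurs in $a^\chi$. Hence for any characters $\chi_u$, the functions $a^{\chi_u}|_{T_u}$ form a nowhere vanishing section of $\bigoplus_{u\in\UU'}\ell_u^{\chi_u}$. In either case this contradicts Lemma~\ref{lem:euler}.

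\emph{Case (S): finiteness.} Let $\chi(g_i)=-1$ for all $i$. For $c\in P$, the representation induced from the character $\chi$ of the isotropy group at $c$ has a vector state $\omega_c$ on $C^*(G)$ with
\[
\omega_c(a^*a')=\sum_{u\in\UU}\overline{a^\chi(\gamma_u)}\,a'^{\chi}(\gamma_u)\qquad(a,a'\in C_c(G)).
\]
Here $\gamma_u$ is any arrow from $c$ to $u(c)$.

Suppose that the unit of $C^*(G)$ is infinite. By simplicity there are two isometries with orthogonal ranges \cite{Cu}. Approximate them by $v_1,v_2\in C_c(G)$ with $\|v_i^*v_l-\delta_{il}1\|<\frac14$. For every $c$ the Gram matrix $(\omega_c(v_i^*v_l))_{i,l}$ is invertible. So $v_1^\chi$ and $v_2^\chi$ are everywhere linearly independent sections of $\C\oplus F$, where $F=\bigoplus_{u\in\UU'}\ell_u^\chi\otimes\C$ for a finite set $\UU'\not\ni u_0$.

Thus $\C\oplus F\cong\C^2\oplus F'$, where $F'$ has smaller rank than $F$. The top Stiefel--Whitney class of $F$ therefore vanishes after any pullback, contrary to Lemma~\ref{lem:euler}. So $C^*(G)$ is finite. It is not stably finite, because a unital, exact, stably finite $C^*$-algebra has a tracial state \cite{BH,Haa}.

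\emph{Case (T): pure infiniteness.} Fix $j$ and regard $\widetilde M_j$ as a torus in $\C^{a_j}$. Put $\phi(s)=\prod_\nu\frac12(1+s_\nu)$. For $s\in\C$ with $|s|=1$ we have
\[
|1+s|^2+|1-s|^2=4,\qquad\overline{(1+s)}(1-s)+\overline{(1-s)}(1+s)=0 .
\]
Hence, summing over a fibre of $\widetilde M_j\to M_j$,
\begin{equation}\label{eq:phi}
\sum_s\overline{\phi(s)}\,\phi(hs)=\delta_{h,1}\qquad(h\in H_j).
\end{equation}
The germs of the steps $\beta_{1,s}$ of type $j$ form a compact open subset of $G$. Nontrivial elements of $H_j$ have nontrivial germs, so this subset is a copy of $X\times_{M_j}\widetilde M_j$. Let $w_j\in C_c(G)$ take the value $\phi(s)$ at $(x,s)$ and vanish elsewhere. By \eqref{eq:rel}, $w_j^*w_j$ is supported on germs of $H_j$, with the values \eqref{eq:phi}. So $w_j$ is an isometry, and $w_jw_j^*\le1_{X_j}$. In particular the unit is properly infinite.

Let $f\in C(X)$ be positive and nonzero. By minimality, some bisection maps a neighbourhood of a point of $Y$ into $\{f>0\}$. By \eqref{eq:dense}, this neighbourhood contains some $X_j$. Hence $1\precsim1_{X_j}\precsim f$ in the Cuntz order, and $f$ is properly infinite. For a minimal effective groupoid, $C^*_r(G)$ is purely infinite as soon as all nonzero positive functions on the unit space are infinite \cite[Theorem~4.1]{BCS}. So $C^*(G)$ is a UCT Kirchberg algebra.
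\end{proof}

Theorems~\ref{thm:finite} and~\ref{thm:traceless}, together with Proposition~\ref{prop:G}, prove Theorem~\ref{thm:main}. For Corollary~\ref{cor:dichotomy}, take $C(X)\subset C^*(G)$ in Case (S); it is a Cartan subalgebra with trivial twist because $G$ is effective \cite{Re08}.

\begin{remark}
The groupoids of Part~III have isotropy over $P$, and the proof uses it. We do not know whether the groupoids in Theorem~\ref{thm:main}(b),(c) can be chosen principal, or whether every unital UCT Kirchberg algebra occurs in (b).
\end{remark}

%======================================================================
\end{document}
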